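\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Heat}{\mathbf H}\newcommand{\one}{\mathbf 1}
\newcommand{\sC}{\mathscr C}\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fe}{\mathfrak e}\newcommand{\fr}{\mathfrak r}
\newcommand{\sd}{\mathsf d}\newcommand{\sR}{\mathsf R}
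\newcommand{\negl}{\mathrm{neg}}\newcommand{\Tan}{\operatorname{Tan}}

\title[The lower strata in the Stefan problem]{The analytic structure of the lower strata of the singular set in the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every solution of the Stefan problem in $\R^n$ and every $1\le m\le n-2$, the stratum $\Sigma_m$ of the singular set is a real analytic $m$-dimensional manifold, locally contained in a time slice, outside a countably $(m-1)$-rectifiable set.

In particular, in $\R^3$ every neck pinch is either isolated or lies on an analytic curve along which the ice vanishes simultaneously, and singular times can accumulate only at points of the maximal stratum.
\end{abstract}

\maketitle

\section{Introduction}

The one-phase Stefan problem models ice melting in water. The primitive in time $u$ of the temperature solves (see \cite{Duv})
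\begin{equation}\label{stefan}
(\Delta-\partial_t)u=\one_{\{u>0\}},\quad u\ge0,\quad \partial_tu\ge0,\quad \partial_tu>0\ \text{ in }\{u>0\},
\end{equation}
in a cylinder $\Omega\times(0,T)\subset\R^n\times\R$, and the ice is the set $\{u=0\}$. By \cite{Caf77,KN}, the free boundary is smooth away from a closed set $\Sigma$. At each $Z\in\Sigma$ the solution has a unique blow-up $p_Z(X)=\frac12X\cdot A_ZX$, with $A_Z\ge0$ of trace one \cite{Bla,LM}, and one sets
\[
\Sigma_m:=\{Z\in\Sigma:\dim\ker A_Z=m\},\qquad 0\le m\le n-1 .
\]
In $\R^3$, the points of $\Sigma_0$, $\Sigma_1$, $\Sigma_2$ are those where the vanishing ice looks like a grain, a neck, and a sheet.

Figalli, Ros-Oton and Serra \cite{FRS} proved that $\Sigma_m$ has parabolic dimension at most $m$, and rectifiability was established in \cite{Col}. For the maximal stratum $\Sigma_{n-1}$ there are expansions to all orders \cite{FRS,Col}, and Colombo and Figalli \cite{CF} showed that it is discrete for generic solutions. In the lower strata such polynomial expansions do not exist, because the ice melts at rates with logarithmic corrections \cite{HV,HR,FRT}. These strata are known to lie on $C^1$ manifolds with a logarithmic modulus \cite{FRT}. Very recently, Long \cite{Lon} found the exact melting rates, covered the strata by countably many $C^{1,\alpha}$ graphs, and proved that the singular times have dimension zero in every $\R^n$.

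All these results bound the size of $\Sigma$. None of them prevents a tube of ice in $\R^3$ from pinching along a Cantor set, at uncountably many different times. Long's theorem also holds for smooth variable coefficients, and in that class he constructs planar solutions with uncountably many singular times. One therefore expects that any further progress must use analyticity. We address the following question:
\begin{center}\emph{Do the lower strata of an arbitrary solution behave like analytic sets?}\end{center}

Let $\Tan(\Sigma,Z_0)$ be the set of limits of $(Z_i-Z_0)/|Z_i-Z_0|$ for $\Sigma\ni Z_i\to Z_0$, where $|\cdot|$ is the Euclidean norm of $\R^{n+1}$. Our main result is the following dichotomy.

\begin{theorem}\label{main}
Let $u$ be a bounded solution of \eqref{stefan}, let $1\le m\le n-2$, and let $Z_0=(X_0,t_0)\in\Sigma_m$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
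\item Near $Z_0$ we have $\Sigma=\mathcal M\times\{t_0\}$, where $\mathcal M\subset\R^n$ is a real analytic $m$-dimensional manifold, and there is no ice for $t>t_0$.
\item There is a homogeneous polynomial $P\not\equiv0$ on $\ker A_{Z_0}$ such that $\Tan(\Sigma,Z_0)\subset\{P=0\}\times\{0\}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
For $1\le m\le n-2$, the stratum $\Sigma_m$ is the union of a relatively open subset of $\Sigma$, which is locally a real analytic $m$-manifold in a time slice, and of a countably $(m-1)$-rectifiable set. Every point of $\Sigma_1$ is either isolated in $\Sigma$, or has a neighborhood in which $\Sigma$ is an analytic curve in a time slice.
\end{corollary}

\begin{corollary}\label{cor2}
Let $n=3$. If singular points with pairwise distinct times converge to $Z\in\Omega\times(0,T)$, then $Z\in\Sigma_2$. If $\Sigma$ is compact and $\Sigma_2=\emptyset$, there are finitely many singular times, and $\Sigma$ is a finite union of points and closed analytic curves.
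\end{corollary}

No genericity, symmetry, or analyticity of the data is assumed. We do not treat the maximal stratum, so whether singular times can accumulate at its points remains open. For the corresponding finiteness questions in mean curvature flow, see \cite{CM,MCF}.

\subsection{Strategy of the proof}
Write $X=(x,z)$ with $z\in\ker A_{Z_0}$. Near $Z_0$ the ice is a thin tube. Heuristically, its slice at $z$ disappears at a time $T(z)$, and singular points are critical points of $T$. We want to show that $T$ either vanishes to finite order or is constant. The difficulty is that $T$ has no reason to be analytic, since every slice that disappears sends a nonanalytic signal to the others.

We instead construct, for each small $\tau$, a holomorphic function $b_\tau(z)$. It is the correction that must be applied near time $-\tau$ in order to make all slices vanish at the same time, and it plays the role of $-T$. The construction needs a bound for the linearized problem that is uniform up to the singular time. The delicate point is a neutral mode, on which the nonlinear terms have a nonintegrable effect. We show that the Jacobi field generated by scaling supplies exactly the damping needed.

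Comparing the functions $b_\tau$ at different scales gives two cases. Either they vanish to a fixed finite order, which leads to (b), or they are exponentially small near the origin. In the second case, the smallness propagates to a fixed complex domain. This allows us to show that the true solution stays holomorphic in $z$ up to time $-\tau^2$, and an iteration gives (a).

Three devices are borrowed from other contexts: the reduction of a free boundary problem to a fully nonlinear Dirichlet problem \cite{BHL}, the parameter trick for analyticity \cite{Ang,EPS}, and the stopping of an iteration at exponential accuracy \cite{Nei}.

\subsection{Structure of the paper}
Section \ref{s2} describes the solution near a non-isolated singular point, and Section \ref{s3} studies the linearized problem. In Section \ref{s4} we construct $b_\tau$, and in Section \ref{s5} we prove analyticity of the solution along the tube. Section \ref{s6} deals with the order of vanishing, and Section \ref{s7} concludes the proof.

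\section{Preliminary results}\label{s2}

Set $\Heat:=\Delta-\partial_t$, $\theta:=\partial_tu$, and $\sC_r:=B_r\times(-r^2,0]$. We assume $Z_0=(0,0)$, put $k:=n-m\ge2$, and choose coordinates $X=(x,z)\in\R^k\times\R^m$ in which $p:=p_{Z_0}=\frac12x\cdot Ax$ with $A>0$. Constants may depend on $u$. A \emph{solution of the obstacle problem} is a continuous function $u_1\ge0$ with $\Heat u_1=\one_{\{u_1>0\}}$.

\subsection{Classical estimates}
We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item The function $u$ is $C^1$, and $C^{1,1}$ in space, and $\theta$ is subcaloric \cite{Caf77,CaF}. If $u_i\ge0$ and $\Heat u_i=\one_{\{u_i>0\}}+e_i$, then $\Heat|u_1-u_2|\ge-|e_1-e_2|$ by Kato's inequality.
\item If solutions of \eqref{stefan} converge uniformly near a regular point of the limit, then near that point their free boundaries converge smoothly, and so do the solutions up to the free boundary \cite{Caf77,KN}, \cite[Lemma 2.8]{CF}. Entire stationary solutions with quadratic growth are convex \cite{Caf98}.
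\item The map $Z\mapsto p_Z$ is continuous on $\Sigma$, and $u(Z+\cdot)=p_Z+o(r^2)$ in $\sC_r$, locally uniformly in $Z\in\Sigma$ \cite{Bla,LM}.
\item There is $h(r)\to0$, with $h(\sigma r)/h(r)\to1$ locally uniformly in $\sigma>0$, such that the functions $(u-p)(r\cdot,r^2\cdot)/(r^2h(r))$ are precompact in $L^2_{\rm loc}(\R^n\times(-\infty,0])$ as $r\to0$. Every limit is a nonzero caloric polynomial $q=at+a'|x|^2-z\cdot Bz$ with $a,a'\ge0$ \cite[Section 5 and Proposition 6.7]{FRS}. Moreover $(D^2u)_-\le C\theta$ locally \cite[Section 3]{FRS}.
\end{enumerate}
The last inequality gives $B\le Ca$. If $a=0$, caloricity would force $q=0$. Hence $a\ge c>0$ for all limits. The convergence is smooth away from $\{x=0\}$, so
\begin{equation}\label{temp}
\theta\asymp h(r)=r^{o(1)}\qquad\text{in }\sC_r\cap\{|x|\ge r/10\}.
\end{equation}

\subsection{Differences of solutions at singular points}
We say that $Z$ is \emph{$(r_0,R)$-singular} for $u_1$ if $|u_1(Z+\cdot)-p|\le\delta_0r^2$ in $\sC_r$ for all $r\in(r_0,R]$. The constant $\delta_0$ is fixed by the next lemma.

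\begin{lemma}\label{diff}
There are $\delta_0,c,C>0$ such that the following holds for solutions $u_1,u_2$ of the obstacle problem and $r_0<r\le R$.
\begin{enumerate}[label=(\alph*)]
\item If the origin is $(r_0,R)$-singular for both, then
\[
\|u_1-u_2\|_{L^\infty(\sC_r)}\le C(r/R)^{3/2}\big(\|u_1-u_2\|_{L^\infty(\sC_R)}+R^{3/2}r_0^{1/2}\big).
\]
\item Let the origin be $(r_0,4R)$-singular for $u_1$, and let $(\xi,0)$ be $(r_0,4R)$-singular for $u_2$, where $\xi\in\R^k\times\{0\}$ and $|\xi|\le R$. If $\|u_1-u_2\|_{L^\infty(\sC_{2R})}+R^{3/2}r_0^{1/2}\le\cE\le cR^2$, then
\[
|\xi|\le C\cE/R,\qquad \|u_1-u_2(\cdot+\xi,\cdot)\|_{L^\infty(\sC_r)}\le C(r/R)^{3/2}\cE .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $R=1$.

(a) Suppose the claim fails with $\delta_0=1/j$ and $C=j$, and let $w_j$ be the difference. The quantity $r^{-3/2}\|w_j\|_{L^\infty(\sC_r)}$ is at most $2r^{1/2}$. Let $\Theta_j$ be its maximum over $[r_0,1]$, attained at $r_j$. Then $r_j\to0$ and $r_0/r_j\to0$.

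The functions $w_j(r_j\cdot,r_j^2\cdot)/(\Theta_jr_j^{3/2})$ are eventually bounded by $\sigma^{3/2}$ in $\sC_\sigma$, for each $\sigma>0$, and caloric on each compact subset of $\{x\ne0\}$. Since $k\ge2$, the set $\{x=0\}$ is removable for the limit. The limit is thus an ancient caloric function bounded by $\sigma^{3/2}$ in every $\sC_\sigma$, so it is zero. The absolute values are subcaloric, so the convergence is uniform in $\sC_1$. This contradicts the normalization.

(b) Evaluating at $(\xi,0)$ gives $|\xi|^2\le C\cE$, so $\xi$ is small. By (a), the last norm in the statement is at most $Cr^{3/2}(\cE+|\xi|)$. For $10|\xi|+r_0<\sigma<1$, interior estimates for $u_2-p$ show that $|u_2(\cdot+\xi,\cdot)-u_2|\ge c\sigma|\xi|$ somewhere in $\sC_\sigma$. Hence $c\sigma|\xi|\le\cE+C\sigma^{3/2}(\cE+|\xi|)$, and it suffices to fix $\sigma$ small.
\end{proof}

\begin{lemma}\label{secant}
We have $\Tan(\Sigma,0)\subset\{x=0,t=0\}$, also when $m=0$. If $\Tan(\Sigma,0)$ spans this space, then
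\begin{equation}\label{quiet}
|\nabla_zu|\le Cr^{3/2}\quad\text{in }\sC_r\quad\text{for small }r,
\end{equation}
and singular points $Z_*=(x_*,z_*,t_*)$ near the origin satisfy $|x_*|\le C|z_*|^{3/2}$ and $|t_*|\le|z_*|^{12/5}$.
\end{lemma}

\begin{proof}
By (F3) and Lemma \ref{diff}(a) with $r_0=0$,
\begin{equation}\label{transl}
|u(Z_*+\cdot)-u|\le C|Z_*|r^{3/2}\quad\text{in }\sC_r .
\end{equation}
Thus $|e\cdot\nabla u+\sigma\theta|\le Cr^{3/2}$ for $(e,\sigma)\in\Tan(\Sigma,0)$. Since $\nabla u=\nabla p+o(r)$, \eqref{temp} gives $\sigma=0$, and then $e\cdot\nabla p\equiv0$. This proves the first claim and \eqref{quiet}.

Now take $r=C(|x_*|+|z_*|+|t_*|^{1/2})$ with $C$ large. Evaluate \eqref{transl} at $(x,0,-r^2/2)$, where $|x|=r/2$ and $x$ is parallel to $x_*$, oriented so that $x_*\cdot Ax$ and $t_*$ do not have opposite signs. By \eqref{temp} and \eqref{quiet}, we get $r|x_*|+h(r)|t_*|\le Cr^{5/2}$. Hence $r\asymp|z_*|$, and the bounds follow.
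\end{proof}

If $\Tan(\Sigma,0)$ does not span, Theorem \ref{main}(b) holds with $P$ linear. \emph{From now on we assume that it spans.}

\subsection{The central slice}
For $t<0$ we write $r=\sqrt{-t}$, $y=x/r$, $s=-\log(-t)$, and a prime denotes $d/ds$. Let $\Heat_x:=\Delta_x-\partial_t$ and $\cL:=\Delta_y-\frac12y\cdot\nabla_y$. Then $\Heat_xw=f$ if and only if $W=w/|t|$ solves $(\cL+1-\partial_s)W=f$.

We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the product and norm of $L^2(\gamma)$, where $d\gamma=c\,e^{-|y|^2/4}dy$. Hermite polynomials of degree $j$ are eigenfunctions of $\cL+1$ with eigenvalue $1-j/2$. If $\Pi$ is the projection onto polynomials of degree at most two, then
\begin{equation}\label{gap}
\|\nabla W\|^2\ge\tfrac32\big(\|W\|^2-\|\Pi W\|^2\big).
\end{equation}

Fix a cutoff $\xi_0(x)$ with small support, equal to one near the origin, and set
\[
U:=p+\xi_0\,(u(x,0,t)-p),\quad V:=\frac{U-p}{|t|},\quad \cO:=\{U>0\},\quad E:=(\Heat_xU-1)\one_\cO .
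\]
Let $h_*:=|y|^2/(2k)-1$. We define $\cA,\epsilon,\rho,\mu$ by
\[
\cA:=\frac{\langle V,h_*\rangle}{\|h_*\|^2}=\epsilon^2\lambda,\qquad \rho:=\epsilon r,\qquad \mu:=\frac{\epsilon^k}{\lambda},
\]
where $\lambda:=\log(1/\epsilon)$ if $k=2$, and $\lambda:=1$ if $k\ge3$. Finally, $\sd(x,t)$ is the distance from $x$ to $\mathcal I_t:=\{U(\cdot,t)=0\}$.

The next lemma is a rough form of the asymptotics in \cite[Section 8]{Lon}. We include a proof.

\begin{lemma}\label{slice}
There are $K\ge2$ and $c_0>0$ such that, as $t\uparrow0$:
\begin{enumerate}[label=(\roman*)]
\item $\cA\asymp h(r)$. Also $V/\cA\to h_*$ and $\partial_tU/\cA\to1$, in $L^2(\gamma)$ and locally uniformly in $\{y\ne0\}$, and $|\partial_tU|\le C\cA(1+|y|)$.
\item $\mathcal I_t$ contains a ball of radius $c_0\rho$ and lies in $B_{K\rho/2}$. Near $\mathcal I_t\times\{0\}$, the solution and its free boundary are uniformly smooth at the parabolic scale $\rho$. Moreover $U\asymp\sd^2$.
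\item $|D_x^j\partial_t^iE|\le C(|x|+r)^{1/3-j-2i}$ in $\cO$, for $j+2i\le4$.
\item $-\cA'\asymp\epsilon^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{quiet}, the limits in (F4) do not depend on $z$, so they are positive multiples of $t+|x|^2/(2k)$. Since $|u-p|$ and $\theta$ are subcaloric, we have $|u-p|\le Chr^2$ and $\theta\le Ch$ in $\sC_{2r}$, where $h=h(r)$. This gives (i).

Let $\bar\rho=o(r)$ be the largest value of $|x|\le r$ among ice points $(x,z,t)$ with $|z|\le r$. Average $(u-p)(x,\cdot,t)$ against a smooth probability density at scale $r$, supported in $\{|z|\le r\}$, and call the result $\bar V(x)$. By \eqref{quiet},
\[
\Delta\bar V=-\bar\chi+O(h),\qquad \bar V(0)=O(r^{5/2}),\qquad \nabla\bar V(0)=O(r^{5/4}).
\]
Here $\bar\chi\in[0,1]$ is the average of the indicator of the ice, and it is supported in $\overline{B}_{\bar\rho}$. For the gradient we used that $u\ge0$ is $C^{1,1}$. For a small fixed $\delta$, the mean of $\bar V$ on $\partial B_{\delta r}$ is comparable to $-hr^2$. If $G$ is the Green function of $B_{\delta r}$, Green's formula gives
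\begin{equation}\label{green}
\int G(0,x)\bar\chi\,dx\asymp hr^2 .
\end{equation}
In particular $\log(r/\bar\rho)\le C\log(1/h)$.

The potential of $\bar\chi$ has gradient $O(\bar\rho)$, and the rest of $\bar V$ has a log-Lipschitz gradient. Therefore
\[
|\bar V|\le C\bar\rho|x|+Ch\log(1/h)|x|^2\qquad\text{for }\bar\rho\le|x|\le r/2 .
\]
Rescale $u$ by $\bar\rho$ around $(0,z,t)$, with $|z|\le r$. Since $r^{5/2}\ll\bar\rho^2$ and $\theta\to0$, along subsequences we obtain an entire solution $U_\infty(x)$, the same for all these $z$. It satisfies $|U_\infty-p|\le C|x|$ for $|x|\ge1$.

Its contact set is convex and bounded, and contains the origin and a unit vector. If this set had empty interior, $U_\infty-p$ would be affine and the set would be a point. So it is a convex body, all its boundary points are regular, and (F2) applies. Then \eqref{green} gives $\bar\rho\asymp\rho$, and (ii) follows.

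The function $\nabla_zu$ is caloric in $\{u>0\}$ and vanishes on the free boundary. Where $\xi_0=1$ we have $E=-\Delta_zu$. So (iii) follows from \eqref{quiet} and Schauder estimates at the scale $|x|+\rho=(|x|+r)^{1+o(1)}$. Finally,
\begin{equation}\label{eqV}
\partial_sV=(\cL+1)V+\one_{\mathcal I_t}-E,
\end{equation}
and testing with $h_*$ gives (iv).
\end{proof}

By (iv), $\epsilon'=o(\epsilon)$ and $(\cA/\epsilon^k)'\asymp1/\lambda$. Hence, for large $s_0\le s$,
\begin{equation}\label{integrals}
\int_s^\infty\mu\le C\cA(s),\qquad \int_{s_0}^s\frac1\lambda\le C\frac{\cA}{\epsilon^k}(s).
\end{equation}

The Jacobi field generated by scaling is $Y_*:=U-\frac12x\cdot\nabla U-t\partial_tU=|t|\partial_sV$. It vanishes on the ice, and $\Heat_xY_*=-\frac12(x\cdot\nabla+2t\partial_t)E$ in $\cO$.

\begin{lemma}\label{scaling}
The function $W_*:=\partial_sV$ satisfies $W_*/\cA'\to h_*$ in $L^2(\gamma)$ and $|W_*|\le C\epsilon^k(1+|y|)^3$. Moreover $\cA|W_*|\le C\epsilon^k(\epsilon^2+|y|^2)$ for $|y|\le4k$.
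\end{lemma}

\begin{proof}
Test \eqref{eqV} with Hermite polynomials of degree at most two, integrating backward from $s=\infty$ for the degrees zero and one. We get $\|\Pi W_*\|\le C\epsilon^k$, and the moments of $W_*$ against harmonic quadratic polynomials are $O(\epsilon^{k+2})$. By \eqref{gap},
\[
\tfrac12(\|W_*\|^2)'\le-\tfrac12\|W_*\|^2+\tfrac32\|\Pi W_*\|^2+Cr^{1/3}\|W_*\| .
\]
So $\|W_*\|\le C\epsilon^k$, and the local sup estimate for $|Y_*|$ at the scale $|x|+r$ gives the first pointwise bound.

Any limit of time translates of $W_*/\epsilon^k$ is a solution of $\partial_sW=(\cL+1)W$ on $\R^k\times\R$ that is bounded in $L^2(\gamma)$. It therefore lies in the kernel of $\cL+1$, and the moments identify it as a multiple of $h_*$. This proves the convergence.

The last bound follows from the first one if $k\ge3$. Let $k=2$, fix $t_1$, and take $B_{c_0\rho}(x_1)\subset\mathcal I_{t_1}$, with $r,\rho,\epsilon$ evaluated at $t_1$. This ball is in the ice at all earlier times. On $[2t_1,t_1]$, multiply $|Y_*|/(r^2\epsilon^2)$ by a cutoff in time and compare it, in $\{c_0\rho<|x-x_1|<r\}$, with
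\[
C_1\frac{\log(|x-x_1|/c_0\rho)}{\log(r/c_0\rho)}-C_2\frac{|x-x_1|^2-c_0^2\rho^2}{r^2},\qquad C_1\gg C_2\gg1 .
\]
This gives $|W_*|\le C\epsilon^2\log(2+|y|/\epsilon)/\lambda$, which implies the claim.
\end{proof}

\section{Properties of the linearized operator}\label{s3}

The \emph{cell} at $(x,t)$ is $\cO\cap(B_\rho(x)\times(t-\rho^2,t])$, with $\rho=\rho(t)$. We write $[\cdot]_0$ and $[\cdot]_2$ for the parabolic $C^{1/2}$ and $C^{2+1/2}$ norms on a cell, after rescaling it to unit size. Set
\begin{gather*}
\|f\|_\cY:=\sup\frac{[f]_0}{\one_{\{|x|\le2K\rho\}}+\mu(1+|y|)^2},\\
\|w\|_\cX:=\sup\Big(\frac{[w]_2}{|x|^2+\rho^2}+\frac{[\nabla w]_0}{r(1+|y|)^2}\Big).
\end{gather*}
We fix a smooth cutoff $\varkappa=\varkappa_0(\sd/\rho)$, equal to one near the ice. Its support lies in $B_{K\rho}$, in a collar where $\nu:=\nabla\sd$ is smooth and $\partial_\nu U\asymp\sd$. We also fix a smooth function $\chi_\tau(t)=\chi(t/\tau)$, equal to $0$ for $t\le-\tau$ and to $1$ for $t\ge-\tau/2$. A dot denotes $\partial_t$.

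\begin{proposition}\label{linear}
For small $\tau$ there is a real linear map $\mathcal S\colon f\mapsto(w,c,b)$, with $c\in\C^k$ and $b\in\C$, defined on those $f\in\cY$ that vanish for $t\le-\tau$, such that
\[
\Heat_xw+\dot\chi_\tau\,(c\cdot\nabla U-b\,\partial_tU)=f\ \text{ in }\cO,\qquad w=0\ \text{ on }\partial\cO\text{ and for }t\le-\tau .
\]
With $C$ independent of $\tau$, and $\mu$ evaluated at $t=-\tau$,
\[
\|w\|_\cX+\frac{|c|}{\mu\sqrt\tau}+\frac{|b|}{\tau}\le C\|f\|_\cY .
\]
\end{proposition}

\begin{proof}
Assume that $f$ is real and $\|f\|_\cY=1$. Consider the functions
\[
Y_0=\partial_tU,\qquad Y_i=(A^{-1}\nabla U)_i\ \ (1\le i\le k),\qquad Y_*,\qquad Y_\alpha=(1-\varkappa)h_\alpha(x),
\]
where $h_\alpha$ runs over an orthonormal basis of the harmonic quadratic forms. They all vanish on the ice. By Lemmas \ref{slice} and \ref{scaling}, there are factors
\[
n_0=\cA/|t|,\qquad n_i\asymp1/r,\qquad |n_*|\asymp\epsilon^k,\qquad n_\alpha=1
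\]
such that the functions $\tilde Y_j:=Y_j/(|t|n_j)$ converge in $L^2(\gamma)$ to an orthonormal Hermite basis $(\tilde h_j)$ of the range of $\Pi$. They are bounded by $C(1+|y|)^3$.

\smallskip\noindent\textbf{Step 1.}
Let $w^\perp=|t|W$ solve, with zero initial and boundary data,
\[
(\cL+1-\partial_s)W=f+2\sum_j\langle W,\tilde h_j\rangle\tilde Y_j .
\]
We claim that $|W|\le C\epsilon^2$ for $|y|\le4k$.

Extend $W$ by zero to the ice. It vanishes on a ball of radius $c_0\epsilon$, so Poincar\'e's inequality gives $|\langle f,W\rangle|\le C\mu\|W\|+C\epsilon^{k/2+1}\|\nabla W\|$. By \eqref{gap},
\[
\tfrac12(\|W\|^2)'\le-\tfrac16\|\nabla W\|^2-\tfrac15\|W\|^2+|\langle f,W\rangle| .
\]
Hence $\|W\|\le C\epsilon^2$. Next fix $t_1$ and $B_{c_0\rho}(x_1)\subset\mathcal I_{t_1}$. For $C$ large, the function
\[
\Big(|w^\perp|-C\rho^2\big(1-(c_0\rho/|x-x_1|)^{k-1}\big)_+\Big)_+
\]
is subcaloric on $B_{8kr}\times[2t_1,t_1]$, up to an error $O(\epsilon^2)$. The local sup estimate proves the claim.

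\smallskip\noindent\textbf{Step 2.}
We show that $|\langle W,\tilde h_j\rangle|\le C\mu$. Let $g$ be the continuous function that is $0$ for $|y|\le2K\epsilon$, is $1$ for $|y|\ge1$, and is harmonic in between. The total masses of $\Delta g$, $\nabla g$, $\partial_sg$ and $1-g$ are $O(\epsilon^{k-2}/\lambda)=O(\mu/\epsilon^2)$.

By Step 1, $a_j:=\langle W,g\tilde h_j\rangle$ equals $\langle W,\tilde h_j\rangle+O(\mu)$. Testing the equation with $g\tilde h_j$ gives
\[
a_j'=(\mu_j-2)a_j+o(1)\max_i|a_i|+O(\mu),
\]
where $\mu_j\le1$ is the eigenvalue of $\tilde h_j$. Thus $|a_j|\le C\mu$.

\smallskip\noindent\textbf{Step 3.}
We have $\Heat_xw^\perp=f+\sum_j\sigma_j(t)Y_j$, where
\[
|\sigma_0|\le C\mu/\cA,\quad |\sigma_i|\le C\mu/r,\quad |\sigma_*|\le C/(\lambda|t|),\quad |\sigma_\alpha|\le C\mu/|t| .
\]
Set $\beta_j:=\int_{-\tau}^t\sigma_j$ for $j=*,\alpha$, and $\beta_j:=\int_{-\tau}^t\sigma_j-\chi_\tau\int_{-\tau}^0\sigma_j$ for $0\le j\le k$. By \eqref{integrals},
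\[
|\beta_0|\le C|t|\mu/\cA,\quad |\beta_i|\le Cr\mu,\quad |\beta_*|\le C\cA/\epsilon^k,\quad |\beta_\alpha|\le C\cA|_{t=-\tau} .
\]
Let $w:=w^\perp+\sum\beta_jY_j$, $b:=\int_{-\tau}^0\sigma_0$, and $c:=-A^{-1}(\int_{-\tau}^0\sigma_i)_i$. Then $b$ and $c$ obey the stated bounds, and $w$ solves the equation with $f+\sum\beta_j\Heat_xY_j$ in place of $f$.

The extra term has norm $o(1)$ in $\cY$ as $\tau\to0$. For $j=\alpha$ this holds because $\Heat_xY_\alpha$ is bounded and supported in $B_{K\rho}$. For the other indices it follows from Lemma \ref{slice}(iii). A Neumann series removes this term, so it remains to bound $w$.

For $|y|\le4k$, the bounds above and Lemma \ref{scaling} give $|w|\le C(|x|^2+\rho^2)$. For $|y|\ge4k$ we have $|\Heat_xw|\le C\mu|y|^2$. Comparing $w/|t|$ with the barrier $\pm C(|y|^2-|y|)(1+\int_{\log(1/\tau)}^s\mu)$ gives $|w|\le C|x|^2$. Schauder estimates on cells bound $[w]_2$. Interior $C^{1,1/2}$ estimates at the scale $\min(|x|,r)$ bound $[\nabla w]_0$ away from the ice.
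\end{proof}

\section{Approximate solutions with analytic singular set}\label{s4}

We shall fix $\delta_1,\kappa>0$ small and $L$ large, and then take $\tau$ small. Set
\[
\kappa':=\kappa/100,\qquad \Lambda:=\tau^{-\kappa'},\qquad \ell_\tau(t):=\tau^{\kappa'}|t|^{1/2-2\kappa'} .
\]
A quantity is \emph{negligible}, and is denoted by $\negl$, if it is $O(\exp(-\tau^{-c}))$ for some $c>0$ independent of $\tau$. We work with a length $R\ge\tau^{1/2-\kappa}$ and with the convex domains
\[
\cD(a):=\{z\in\C^m:|\operatorname{Re}z|+L|\operatorname{Im}z|<a\},\qquad R/4\le a\le4R .
\]
The letter $\fe$ denotes a number in $[R\tau^{1/100},R]$ with $\fe\ge\tau^{1/2-\kappa}/100$.

\subsection{A fixed domain}
Let $w(x,z,t)$ be defined for $(x,t)\in\cO$ and vanish on $\partial\cO$, and let $c(z,t)\in\C^k$. Let $\xi$ be a cutoff supported in $B_{1/2}$ and equal to one on $B_{1/4}$. Define
\begin{gather*}
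M:=(I+Dc\,Dc^T)^{1/2},\qquad F(x):=x+\xi(x/R)\big(c+(M-I)x\big),\qquad \phi:=w/\partial_\nu U,\\
\Phi:=\big(F(x-\varkappa\phi\nu),z,t\big),\qquad v:=U+(1-\varkappa)w,\qquad \cF(w,c):=\Heat_\Phi v-1 .
\end{gather*}
Here $D=D_z$, and $\Heat_\Phi$ is the pull-back of $\Heat$ by $\Phi$. We write $\Heat_F$ for the pull-back with $\phi=0$. The map $F$ is affine where $\varkappa\ne0$, so these formulas make sense for complex $w$ and $c$ that are holomorphic in $z$.

For small real data, let $\cU:=v\circ\Phi^{-1}$, extended by zero to the deformed ice. It is nonnegative and solves
\[
\Heat\cU=\one_{\{\cU>0\}}(1+\cF\circ\Phi^{-1}).
\]
We say that $(w,c)$ \emph{represents} $u$ if, for real $z$, $\Phi$ maps $\cO$ onto $\{u>0\}$ and $u\circ\Phi=v$. In that case $\cF(w,c)=0$.

Where $\varkappa=0$ we have $\cF=\Heat_F(U+w)-1$. Elsewhere, $\partial_t\phi$ and the second derivatives of $\phi$ occur only multiplied by $\nabla v$, which is divisible by $\partial_\nu U$ near $\partial\cO$. They can thus be expressed through $w=\phi\,\partial_\nu U$. It follows that $\cF$ is a holomorphic function of
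\[
\rho^{-2}w,\quad \rho^{-1}\nabla w,\quad \nabla^2w,\quad \partial_tw,\quad \rho^{-1}\phi,\quad \nabla\phi
\]
and of the derivatives of $c$, with coefficients that are uniformly smooth at scale $\rho$. Here $\nabla=\nabla_{x,z}$. The $[\cdot]_0$ norms of these six quantities are bounded by $C\rho^{-2}[w]_2$, on cells in the variables $(x,z,t)$. The linearization of $\cF$ in $w$ at $(0,0)$ is $\Heat w-\varkappa\phi\,\partial_\nu E$.

Let $\Xi$ be a cutoff in $|x|/\ell_\tau$, equal to one for $|x|\le\ell_\tau$ and zero for $|x|\ge\frac32\ell_\tau$. Set
\[
\cG(w,c):=\cF(w,c)-E-\Heat_xw-\dot c\cdot\nabla_xU .
\]

\begin{lemma}\label{nonlin}
Let $(w,c)$ be holomorphic in $\{|z-z_0|<\fr\}$, where $\fr:=\tau^{1/2-\kappa/2}$. Suppose that, for $t\ge-2\tau$ and $|x|\le2\ell_\tau$, we have $\|w\|_\cX\le\delta$, $|Dc|\le\delta$, and $[\dot c]_0\le\delta\mu/r$, with $\delta$ small. Then $\|\Xi\cG(w,c)\|_\cY\le C\delta^2+\tau^{\kappa/4}$ at $z_0$.
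\end{lemma}

\begin{proof}
By the choice of $M$, we have $M^{-1}(I+Dc\,Dc^T)M^{-1}=I$. So $\Heat_F=\Heat_x+M^{-1}\dot c\cdot\nabla_x$, up to terms that contain $\nabla_z$, $D^2c$, $D^3c$ or $D\dot c$.

By Cauchy's estimates, each of these last terms contributes at most $C(\ell_\tau/\fr)(\ell_\tau/\rho)^2$. Since $\epsilon$ and $\mu$ are $|t|^{o(1)}$, this is $o(\tau^{\kappa/4}\mu)$. The same bound holds for $\varkappa\phi\,\partial_\nu E$. The remaining terms containing $\dot c$ are bounded by $C\delta^2\mu(1+|y|)^2$. All other terms are at least quadratic in $w$ and supported in $B_{K\rho}$, so they are $O(\delta^2)$.
\end{proof}

\subsection{The correction}
\begin{definition}\label{pair}
A \emph{pair of level $\tau$} on $\cD(a)$ is a pair $(w,c)$, defined for $|x|\le R$ and $-2\tau\le t<0$, holomorphic in $z\in\cD(a)$ and real for real $z$, such that:
\begin{enumerate}[label=(A\arabic*)]
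\item it represents $u$ for $t\le-\tau$;
\item $\|w\|_\cX\le\delta_1$ on $\{|x|\le2\ell_\tau\}$, and $[w]_2\le\tau^{-C_0}$ on $\{|x|\le R\}$;
\item $c=c_0(z)+\chi_\tau c_1(z)$, with $\sum_{j\le5}R^{j-1}|D^jc_0|\le\delta_1$ and $\sum_{j\le5}R^j|D^jc_1|\le\delta_1\mu\sqrt\tau$.
\end{enumerate}
In (A3), $\mu$ is evaluated at $t=-\tau$. The constant $C_0$ is fixed in Section \ref{s7}.
\end{definition}

\begin{proposition}\label{picard}
Let $(w,c)$ be a pair of level $\tau$ on $\cD(a)$, with $c_1=0$ and with $\delta_1/2$ in place of $\delta_1$. Suppose that $\|\Xi\cF(w,c)\|_\cY\le\tau^{1/10}$. Then there are $\hat w$, $\hat c(z)$, $b(z)$, holomorphic in $\cD(a-\fe)$ and real for real $z$, such that
\[
\|\hat w\|_\cX+\frac{|\hat c|}{\mu\sqrt\tau}+\frac{|b|}\tau\le C\tau^{1/10}.
\]
The pair $(w+\hat w,c+\chi_\tau\hat c)$ satisfies (A3) with $c_1=\hat c$, has level $\tau$ (the last bound in (A2) increasing by at most one), and
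\begin{equation}\label{controlled}
\big\|\cF(w+\hat w,c+\chi_\tau\hat c)-\dot\chi_\tau\,b\,\partial_tU\big\|_\cY=\negl\qquad\text{on }\{|x|\le\ell_\tau\}.
\end{equation}
\end{proposition}

\begin{proof}
Set $f_0:=0$, $(w_i,c^i,b_i):=\mathcal Sf_i$, and
\[
f_{i+1}:=-\Xi\big(\cF(w,c)+\cG(w+w_i,c+\chi_\tau c^i)-\cG(w,c)\big).
\]
By (A1), each $f_i$ vanishes for $t\le-\tau$. The map $\Xi\cG$ is holomorphic on the ball of pairs described in Lemma \ref{nonlin}. By Cauchy's estimate in that Banach space, its Lipschitz constant on pairs of size $C\delta_1$ is $O(\delta_1)$.

For $\delta_1$ small, Proposition \ref{linear} then shows that $\|f_{i+1}-f_i\|_\cY$ is at least halved at each step, at the price of decreasing $a$ by $CL\fr$. We stop at $i=\lfloor\Lambda\rfloor$, when the total loss is less than $\fe/2$. The function in \eqref{controlled} equals $f_i-f_{i+1}$, which is $O(2^{-\Lambda})$. Condition (A3) follows from Cauchy's estimates, since $(R/\fe)^5\tau^{1/10}\le\tau^{1/20}$.
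\end{proof}

\subsection{Comparison in shrinking regions}
\begin{lemma}\label{compare}
Fix $c\in(0,1]$ and let $-\tau\le t_1<t_2\le0$. Suppose that $0\le u_i\le1$ and $\Heat u_i=\one_{\{u_i>0\}}+e_i$ in $\{|X-X_*|<c\ell_\tau(t),\ t_1<t<t_2\}$. Then, where $|X-X_*|<c\ell_\tau/2$,
\[
|u_1-u_2|\le\sup_{t=t_1}|u_1-u_2|+\int_{t_1}^{t_2}\sup_X|e_1-e_2|\,dt+e^{-\Lambda/2}.
\]
\end{lemma}

\begin{proof}
We have $|t|/\ell_\tau^2=\Lambda^{-2}(|t|/\tau)^{4\kappa'}$. It follows that
\[
\exp\big(\Lambda(|X-X_*|^2/(c\ell_\tau)^2-1)+1-(|t|/\tau)^{4\kappa'}\big)
\]
is supercaloric. It is at least one on the lateral boundary, so the claim follows from (F1).
\end{proof}

\begin{remark}\label{bar}
Let $\cU$ come from the pair given by Proposition \ref{picard}. Take $z_*$ real, set $X_*:=(c(z_*,0),z_*)$, and let $\tau^2\le\tau'\le\tau$. Let $\bar\cU$ solve the obstacle problem in $B_{\ell_{\tau'}(-\tau'/2)/4}(X_*)\times(-\tau'/2,0]$, with initial datum $\cU(\cdot,-\tau'/2)$ and lateral datum constant in time. By Lemma \ref{compare}, $\bar\cU-\cU$ is negligible for $|X-X_*|<\ell_{\tau'}/8$.

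In that region $|\cU-p(\cdot-X_*)|\le C\delta_1(|X-X_*|^2+|t|)$. For each small $\sigma$, we start from time $-\sigma^2$ and use that $|\bar\cU-p(\cdot-X_*)|$ is subcaloric. If $\delta_1\ll\delta_0$, this shows that \emph{$(X_*,0)$ is $(r_0,\sqrt{\tau'}/2)$-singular for $\bar\cU$, with $r_0$ negligible}. The same holds for any solution that is negligibly close to $\cU$ in this region.
\end{remark}

\section{Analyticity along the tube}\label{s5}

\begin{proposition}\label{exact}
The following holds if $\delta_1$, $1/L$ and $\kappa$ are small.
\begin{enumerate}[label=(\roman*)]
\item Let $R=\tau^{1/2-\kappa}$. For $|x|\le R$ and $-2\tau\le t\le-\tau/2$, the solution $u$ is represented by a pair $(w,0)$ that is holomorphic in $\cD(2R)$ and satisfies $[w]_2\le\tau^{1/9}\rho^2$.
\item Let $(w,c)$ be a pair of level $\tau$ on $\cD(a)$ such that $\|\cF(w,c)\|_\cY=\negl$ on $\{|x|\le\ell_\tau\}$. Then, for $t\le-\tau^2/2$, $u$ is represented by $(w+\hat w,c)$, with $\hat w$ holomorphic in $\cD(a-\fe)$. Moreover $[\hat w]_2=\negl$ for $|x|\le\ell_\tau/20$, and $[\hat w]_2\le\tau^{-C_0-C_1}$ for $|x|\le R$, where $C_1$ does not depend on $C_0$.
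\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (ii). Here cells are taken in the variables $(x,z,t)$. We can write
\[
\cF(w+W,c)-\cF(w,c)=\Heat_FW+\cK(W),
\]
where $\cK$ is local and supported in $\{\varkappa\ne0\}$, and $\cK(0)=0$. By the structure of $\cF$, on each cell
\begin{equation}\label{lipK}
[\cK(W_1)-\cK(W_2)]_0\le\delta_2\,\rho^{-2}[W_1-W_2]_2 ,
\end{equation}
where $\delta_2$ is as small as we wish if $\delta_1$ and $\rho^{-2}[W_i]_2$ are small.

\smallskip\noindent\textbf{Step 1.} Let $z$ be real, with $|z|\le a-\fe/8$. By Lemma \ref{compare}, $u-\cU$ is negligible on $\Phi(\{|x|\le\ell_\tau/5\})$. So at scale $\rho$, up to a translation, $u$ is $C\delta_1$-close to $U$. By (F2), it is then close to $U$ in the smooth sense. There is no other ice in $\{|x|\le R\}$: this holds at $t=-\tau$, and it propagates over dyadic time intervals because the ice shrinks.

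We now solve $u(F(x-\varkappa\phi\nu),z,t)=U+(1-\varkappa)\phi\,\partial_\nu U$ for $\phi$ by the implicit function theorem, taking square roots near the ice. This gives a real function $\hat w$ such that $(w+\hat w,c)$ represents $u$. It vanishes for $t\le-\tau$, and $\rho^{-2}[\hat w]_2$ is small near the ice.

If $|u-\cU|\le\delta$ near a point, then $|\hat w|\le C(\rho\sqrt\delta+\delta)$ there, because $\sqrt u$ grows linearly from the free boundary. Also, $\Heat_F\hat w+\cK(\hat w)=-\cF(w,c)$, and by \eqref{lipK} the local Schauder estimate applies to this equation. Hence $[\hat w]_2=\negl$ for $|x|\le\ell_\tau/8$. Elsewhere, $[\hat w]_2\le C\tau^{-C_0}$.

\smallskip\noindent\textbf{Step 2.} Let $\omega(x,z)$ be a product cutoff, equal to one for $|x|\le3R/4$ and $|z|\le a-\fe/4$, and supported in $\{|x|<R,\ |z|<a-\fe/6\}$. Set
\[
S:=\Heat_F(\omega\hat w)+\cK(\omega\hat w).
\]
For $|z|\le a-\fe/4$, the function $S$ extends holomorphically in $z$. Indeed, it equals $-\cF(w,c)$ for $|x|\le3R/4$. For $|x|\ge3R/4$ we have $F=\mathrm{id}$, and $u$ is analytic in space with radius comparable to $R$, which suffices for $L$ large. In all cases $[S]_0$ is polynomially bounded, and it is negligible for $|x|\le\ell_\tau/10$. Away from the support of $\omega$, we use a further cutoff to replace $\Heat_F$ by $\Heat$ and $\cK$ by $0$. The equation is then posed on $\cO\times\R^m$.

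Let $\psi(z)$ be a mollification of $(a-\frac34\fe-|z|)_+$ at scale $\fe/4$. It is $1$-Lipschitz, and lies between $(a-\fe-|z|)_+$ and $(a-\fe/2-|z|)_+$. Let $\zeta\in\C^m$ satisfy $L|\operatorname{Im}\zeta|<1$ and $|\operatorname{Re}\zeta|<\fe/(4La)$. Then $z+\zeta\psi(z)\in\cD(a-\fe/4)$ wherever $\psi>0$. Substituting $z\mapsto z+\zeta\psi(z)$ in the equation, we obtain
\begin{equation}\label{zeta}
\mathbf L_\zeta W+\cK_\zeta(W)=S_\zeta,\qquad W=0\ \text{ on }\partial\cO\times\R^m\text{ and for }t\le-\tau .
\end{equation}
All terms are holomorphic in $\zeta$, and $\cK_\zeta$ satisfies \eqref{lipK} for $L$ large. By (A3),
\[
\mathbf L_\zeta=\operatorname{div}(\mathbf a\nabla)+\mathbf b\cdot\nabla-\partial_t,\qquad |\mathbf a-I|\le C(\delta_1+1/L),\qquad |\mathbf b|\le C/\sqrt\tau .
\]
The time interval has length less than $\tau$. So the Dirichlet problem for $\mathbf L_\zeta$ has a solution operator $\mathcal T$ that obeys the usual energy estimate uniformly. It also obeys the Schauder estimates on cells, since $\mathbf L_\zeta$ is a small perturbation of $\Heat$ at that scale.

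\smallskip\noindent\textbf{Step 3.} We solve \eqref{zeta}. Let $W_0:=\mathcal TS_\zeta$, and use the energy estimate with the weight $e^{2\varphi}$, where
\[
\varphi:=\tau^{-c}\big(1-100|x|^2/\ell_\tau^2\big)_+ .
\]
Here $c\le\kappa'$ is so small that $e^\varphi S_\zeta$ is still polynomially bounded. We have $\partial_t\varphi\le0$ and $\int\sup|\nabla\varphi|^2dt\le C$. So $e^\varphi W_0$ is polynomially bounded in $L^2$. By Schauder estimates, $[W_0]_2$ is negligible for $|x|\le\ell_\tau/20$, and polynomially bounded everywhere.

Cover the support of $\cK_\zeta$ by cells $Q$ of size $\rho_Q$ with bounded overlap. For $f$ supported there, set
\[
N(f)^2:=\sum_Q|Q|\,\rho_Q^2\,[f]_{0,Q}^2 .
\]
On each slice, $\int_{B_{CK\rho}}|W|^2dx\le C\rho^2\int|\nabla_xW|^2dx$ if $W$ vanishes on the ice. This inequality, the energy estimate, and the Schauder estimates give
\[
\sum_Q|Q|\,\rho_Q^{-2}\,[\mathcal Tf]_{2,Q}^2\le CN(f)^2,
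\]
with $C$ independent of $\tau$. Each cell has weight at least $\tau^C$ in these sums. By \eqref{lipK}, the map $f\mapsto-\cK_\zeta(W_0+\mathcal Tf)$ is therefore a contraction on a ball of negligible radius for the norm $N$. Its fixed point gives a solution $W_\zeta$ of \eqref{zeta}, which is holomorphic in $\zeta$ and satisfies the bounds in (ii).

\smallskip\noindent\textbf{Step 4.} For real $\zeta$, the function $(\omega\hat w)(x,z+\zeta\psi(z),t)$ also solves \eqref{zeta}. By Step 1 it corresponds to a point of the same ball, provided we take its radius large enough. So it equals $W_\zeta$. Hence
\[
\psi\,\nabla_zW_\zeta=\nabla_\zeta W_\zeta+(\zeta\cdot\nabla_\zeta W_\zeta)\nabla\psi
\]
for real $\zeta$, and therefore for all $\zeta$. These are the Cauchy--Riemann equations for the function $z+i\zeta'\psi(z)\mapsto W_{i\zeta'}(z)$, where $\zeta'\in\R^m$ and $L|\zeta'|<1$. This function extends $\omega\hat w$ to $\cD(a-\fe)$. For $|x|\ge3R/4$ we already know that $\hat w$ is holomorphic. This proves (ii).

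\smallskip\noindent\textbf{Step 5.} For (i), we repeat the argument with $w=c=0$, $a=4R$, and $\fe=R$, on the time interval $[-R^2,-\tau/2]$. Now $\cF(0,0)=E=O(R^{1/3})$, and $|u-U|\le CR^{5/2}$ by \eqref{quiet}. So Step 1 gives $[\hat w]_2\le\tau^{1/8-C\kappa}\rho^2$.

We include in $\omega$ a cutoff in time, which vanishes at $t=-R^2$ and equals one for $t\ge-R^2/2$. We multiply $\psi$ by a cutoff in time, which vanishes for $t\le-R^2/2$ and equals one for $t\ge-R^2/4$. Then $|\mathbf b|\le C/R$, and no weight is needed. After rescaling by $R$, all cells have size at least $\tau^{2\kappa}$. So Step 3 loses only a factor $\tau^{-C\kappa}$, with $C$ dimensional, and (i) follows for $\kappa$ small.
\end{proof}

\section{The order of vanishing}\label{s6}

Let $R=\tau^{1/2-\kappa}$, and let $w$ be given by Proposition \ref{exact}(i). Then $((1-\chi_\tau)w,0)$ is a pair of level $\tau$ on $\cD(R)$, and it satisfies the assumptions of Proposition \ref{picard}. We denote by $\cU_\tau$ and $b_\tau$ the resulting approximate solution and correction, defined on $\cD(R/2)$. In particular $|b_\tau|\le C\tau^{11/10}$. For $z_*\in\R^m$ with $|z_*|\le\tau^{1/2-3\kappa/4}$, set
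\[
B_\tau(z_*):=\sup\{|b_\tau(z)|:z\in\C^m,\ |z-z_*|\le\tau^{1/2-\kappa/2}\}.
\]

\begin{lemma}\label{meaning}
Let $z_*$ be as above.
\begin{enumerate}[label=(\alph*)]
\item If $\tau^{1+\kappa/8}\le\tau'\le\tau$ and $|z_*|\le(\tau')^{1/2-3\kappa/4}$, then
\[
|b_\tau(z_*)-b_{\tau'}(z_*)|\le\tau^{9\kappa/10}\big(B_\tau(z_*)+B_{\tau'}(z_*)\big)+\negl .
\]
\item If $(x_*,z_*,t_*)$ is a singular point near the origin, then
\[
|z_*|\,|\nabla b_\tau(z_*)|\le\tau^{\kappa/50}B_\tau(z_*)+\negl .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b_\tau$, $B=B_\tau(z_*)$, $X_*=(c(z_*,0),z_*)$, and $r_1:=\tau^{1/2+\kappa/8}$.

\smallskip\noindent\textbf{Step 1.} We show that
\begin{equation}\label{shift}
\cU_\tau-u=-b(z)\theta+O(\tau^\kappa B)+\negl
\end{equation}
for $-\tau/2\le t\le-r_1^2$ and $|X-X_*|<\ell_\tau/4$.

For $|X|\le R$ and $-2\tau\le t\le-r_1^2/2$, we have $|u-U|\le CR^{5/2}\ll\rho^2$. By (F2) and Schauder estimates for $\nabla_zu$,
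\[
\rho|\nabla\theta|+\rho^2|\partial_t\theta|\le C,\qquad |\nabla_z\theta|\le CR^{3/2}\rho^{-2}.
\]
The function $\tilde u(X,t):=u(X,t-\chi_\tau b(z))$ solves
\[
\Heat\tilde u=\one_{\{\tilde u>0\}}+\dot\chi_\tau b\,\theta-\chi_\tau\Delta b\,\theta-2\chi_\tau\nabla b\cdot\nabla_z\theta+\chi_\tau^2|\nabla b|^2\partial_t\theta ,
\]
where $\theta$ and its derivatives are evaluated at the shifted time. By Cauchy's estimates, the last three terms have time integral $O(\tau^\kappa B)$.

The pair defining $\cU_\tau$ has size $O(\tau^{1/10})$, so $|\theta-\partial_tU\circ\Phi^{-1}|\le\tau^{1/20}$ in the region considered. Lemma \ref{compare} and \eqref{controlled} now give $\cU_\tau-\tilde u=O(\tau^\kappa B)+\negl$. A Taylor expansion in time yields \eqref{shift}.

\smallskip\noindent\textbf{Step 2.} Use Remark \ref{bar}, with $\tau'=\tau$ in case (b). Let $u_1:=\bar\cU_\tau$. Let $u_2:=\bar\cU_{\tau'}$ in case (a), and $u_2:=u(\cdot,\cdot+t_*)$ in case (b). Set $r_2:=\sqrt{\tau'}/10$ and $\ell:=\ell_{\tau'}(-\tau'/2)$.

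The functions $u_1$ and $u_2$ are $(r_0,4r_2)$-singular at $(X_*,0)$ and $(X_*+\xi,0)$ respectively, with $r_0$ negligible, $\xi\in\R^k\times\{0\}$ and $|\xi|\ll r_2$. In case (b) this uses (F3) and Lemma \ref{secant}, which also gives $|t_*|\le\tau^{11/10}$. By \eqref{shift}, for $-\tau'/2\le t\le-r_1^2$ and $|X-X_*|<\ell_{\tau'}/10$,
\[
u_1-u_2=\big(\beta_0+\beta_1\cdot(z-z_*)\big)\theta+O(e).
\]
In case (a), the affine function is the Taylor polynomial of $b_{\tau'}-b_\tau$ at $z_*$, and $e=\tau^{\kappa-2\kappa'}(B_\tau+B_{\tau'})+\negl$. In case (b), it is that of $-b-t_*$, and $e=\tau^{\kappa-2\kappa'}B+\tau^{1/20}|\beta_0|+\negl$. We include $r_0^{1/2}$ in the negligible terms.

Set $\cE:=|\beta_0|+\ell|\beta_1|+e$, which is $O(\tau^{11/10})$. By (F1), $|u_1-u_2|\le C\cE$ in $(X_*,0)+\sC_{2r_2}$. Lemma \ref{diff}(b) gives $|\xi|\le C\cE/r_2$, and
\[
u_1-u_2=\xi\cdot\nabla u_2+O\big(((r_1/r_2)^{3/2}+\tau^{1/20})\cE\big)\qquad\text{in }(X_*,0)+\sC_{4r_1}.
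\]
We evaluate this at $t=-r_1^2$ and $|x|=r_1$, first at $z=z_*$, and then at $z=z_*+r_1e'$ for unit vectors $e'$. At these points $\theta=\tau^{o(1)}$ and $|\nabla u_2|\le Cr_1$. Also, $\theta$ and $\nabla u_2/r_1$ vary by at most $\tau^{1/20}$ between them, by \eqref{quiet} and because $u_2-u=O(\tau^{11/10})$ is caloric there. We obtain
\[
\tau^{o(1)}|\beta_0|\le(r_1/r_2)\cE+e,\qquad \tau^{o(1)}r_1|\beta_1|\le\big((r_1/r_2)^{3/2}+\tau^{1/30}\big)\cE+e .
\]
Since $r_1/r_2\le10\tau^{\kappa/16}$ and $\ell/r_2\le\tau^{-3\kappa'/2}$, the terms with $\cE$ can be absorbed, and $\cE\le\tau^{-o(1)}(\ell/r_1)e$. Inserting this bound gives $|\beta_0|+r_1|\beta_1|\le\tau^{-2\kappa'}e$. Both claims follow.
\end{proof}

Let $I(\sR):=[-\sR,\sR]^m$, and let $\mathbb D(\sR)$ be the polydisc of radius $\sR$. Fix $\vartheta\in(0,\kappa/100]$ such that $2$ is an integer power of $1+\vartheta$. Set
\[
\tau_j:=\exp(-(1+\vartheta)^j),\qquad \sR_j:=\tau_j^{1/2-2\kappa/3}=:e^{-\sigma_j},\qquad b_j:=b_{\tau_j}.
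\]

\begin{proposition}\label{dichotomy}
Either Theorem \ref{main}(b) holds, or there is $c>0$ such that $|b_j|\le\exp(-\tau_j^{-c})$ on $I(\sR_j)$ for all large $j$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\sR_{j+3}\le\sR\le\sR_{j-3}$ and $\tau=\tau_j$. On $\mathbb D(2\sR)$, the function $b_j$ differs negligibly from its Taylor polynomial of degree $\lfloor\Lambda\rfloor$. By the Bernstein--Walsh inequality, a polynomial of degree $N$ grows by at most a factor $\exp(CN\sqrt{\delta/\sR})$ at distance $\delta$ from $I(\sR)$. Therefore
\begin{equation}\label{walsh}
B_{\tau_j}(z_*)\le2\|b_j\|_{I(\sR)}+\negl\qquad\text{for }z_*\in I(\sR),
\end{equation}
where $\|\cdot\|_{I(\sR)}$ is the sup norm. Lemma \ref{meaning}(a) gives $c_1>0$ such that
\begin{equation}\label{consist}
\|b_{j+1}-b_j\|_{I(\sR)}\le\tau_j^{\kappa/2}\|b_j\|_{I(\sR)}+\exp(-\tau_j^{-c_1})\qquad\text{for }\sR_{j+3}\le\sR\le\sR_{j-2}.
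\end{equation}

Let $G_j(\sigma):=-\log\sup_{\mathbb D(e^{-\sigma})}|b_j|$. For $\sigma\ge(1-\kappa/2)\sigma_j$ this function is nonnegative and nondecreasing, and it is concave by the three circles theorem. The two constants theorem, applied in each variable, gives
\begin{equation}\label{two}
G_j(\sigma)\le-\log\|b_j\|_{I(e^{-\sigma})}\le(1+C/\sigma_j)G_j(\sigma)\qquad\text{for }\sigma_{j-3}\le\sigma\le\sigma_{j+3}.
\end{equation}

\smallskip\noindent\textbf{Step 2.} Let $g_j:=-\log\|b_j\|_{I(\sR_j)}$, so that $g_j\ge2\sigma_j$. Assume that the second alternative fails. Then $g_{j_0}\le\tau_{j_0}^{-c_1/2}$ for some $j_0$ as large as we like.

Concavity and nonnegativity give $G_j(\sigma_{j+3})\le2G_j(\sigma_j)$. By \eqref{consist} and \eqref{two}, it follows inductively that $g_{j+1}\le3g_j$ and $g_j\le\tau_j^{-c_1/2}$ for $j\ge j_0$. The last term in \eqref{consist} can thus be absorbed, and
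\[
G_j(\sigma_i)=g_i+O(g_j/\sigma_j)\qquad\text{for }|i-j|\le2,\quad j\ge j_0+2 .
\]
By concavity, the slopes $N_j:=(g_j-g_{j-1})/(\sigma_j-\sigma_{j-1})$ satisfy
\[
N_{j+1}\le N_j+Cg_j/\sigma_j^2 .
\]
Let $\bar N_j$ be the maximum of $g_{j_0+1}/\sigma_{j_0+1}$ and of $N_{j_0+2},\dots,N_j$. Then $g_j\le\bar N_j\sigma_j$, and so $\bar N_{j+1}\le(1+C/\sigma_j)\bar N_j$. Since $\sum1/\sigma_j<\infty$, the slopes are bounded above and nonincreasing up to summable errors. They are also bounded below, so they converge to some $d$, and $g_j/\sigma_j\to d\ge2$.

\smallskip\noindent\textbf{Step 3.} We have shown that $\sup_{\mathbb D(\sR_i)}|b_j|=\sR_i^{d+o(1)}$ for $|i-j|\le2$. Apply Cauchy's estimates at the radii $\sR_{j\pm2}$. They show that, for $\sR_{j+1}\le\sR\le\sR_{j-1}$, the homogeneous parts of $b_j$ of degree different from $d$ add up to $O(\sR^{d+c})$ on $\mathbb D(\sR)$.

So $d$ is an integer, and the part $P_j$ of degree $d$ has norm $\sR_j^{o(1)}$. By \eqref{consist}, $\|P_{j+1}-P_j\|\le\sR_j^c\|P_j\|$ for some $c>0$. Hence $P_j\to P\not\equiv0$.

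Let $(x_*,z_*,t_*)$ be singular, with $\sR_{j+1}\le|z_*|\le\sR_j$. Then $B_{\tau_j}(z_*)\le C|z_*|^d$, and Lemma \ref{meaning}(b) gives $\nabla P(z_*)=o(|z_*|^{d-1})$. By Lemma \ref{secant} and Euler's identity, $P$ vanishes on $\Tan(\Sigma,0)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

Assume that the second alternative of Proposition \ref{dichotomy} holds. Let $\tau=\tau_j$ and $\sR=\sR_j$. By Lemma \ref{compare}, $u-\cU_\tau$ is negligible near the tube for $z\in I(3\sR/4)$. So Remark \ref{bar} gives:
\begin{equation}\label{flat}
\begin{gathered}
\text{for each }z_*\in I(\sR/2)\text{ there is }x_*\text{ such that }(x_*,z_*,0)\\
\text{is }(r_0,\sqrt\tau/2)\text{-singular for }u\text{, with }r_0=\negl .
\end{gathered}
\end{equation}
We first transfer this information to corrections that are defined on much larger domains.

\begin{lemma}\label{small}
Let $\tau=\tau_j$ be small, and let $b$ be given by Proposition \ref{picard} for any pair of level $\tau$ and any $R\ge\tau^{1/2-\kappa}$. Then $b$ is negligible on $I(\sR/2)$, with an exponent independent of $R$ and of the pair.
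\end{lemma}

\begin{proof}
Let $z_*$ maximize $|b|$ on $I(\sR/2)$. If the claim fails, then along a sequence $\tau\to0$ the value $|b(z_*)|$ dominates all the negligible errors below, including $r_0^{1/2}$, by every power of $\tau$. As in \eqref{walsh}, and by Cauchy's estimates, $b=(1+o(1))b(z_*)$ for $|z-z_*|\le\ell_\tau(-\tau)$.

Let $D:=\cU-u$ for $t\le-\tau/2$ and $D:=\bar\cU-u$ afterwards, with $\bar\cU$ and $X_*$ as in Remark \ref{bar} for $\tau'=\tau$. Consider
\[
\tilde D(X,t):=\frac{D(X_*+\sqrt\tau X,\tau t)}{b(z_*)\,\cA|_{t=-\tau}} .
\]
It vanishes at $t=-1$. By (F1), \eqref{controlled} and Lemma \ref{slice}(i), it is bounded by $C(1+|X|)$ on larger and larger balls.

Along a subsequence, the rescaled ice of both functions concentrates on an $m$-plane. Away from this plane, $\Heat\tilde D\to\dot\chi_1$ by Lemma \ref{slice}(i). The plane is removable, so $\tilde D\to-\chi_1$ away from it. In particular the limit equals $-1$ for $t\ge-1/2$.

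On the other hand, the point in \eqref{flat} lies within $o(\sqrt\tau)$ of $X_*$. Indeed, $u(\cdot,-\tau)$ is negligible there, and the pair represents $u$ at that time. So Lemma \ref{diff}(b) applies to $\bar\cU$ and $u$. It gives $\limsup\sup_{\sC_\sigma}|\tilde D|\le C\sigma$ for every small $\sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{secant} and Proposition \ref{dichotomy}, it remains to show that \eqref{flat} implies (a).

Fix a small term $\tau^{(0)}$ of the sequence $(\tau_j)$, and set
\[
R:=(\tau^{(0)})^{1/2-\kappa},\qquad \tau^{(i+1)}:=(\tau^{(i)})^2,\qquad \fe_i:=2^{-i}R/100 .
\]
All the $\tau^{(i)}$ belong to the sequence $(\tau_j)$, and $\fe_i$ is an admissible value of $\fe$ at level $\tau^{(i)}$. We construct, for each $i$, a pair of level $\tau^{(i)}$ on a domain $\cD(a_i)$ that satisfies the assumptions of Proposition \ref{picard}, with $a_0=R$ and $a_{i+1}=a_i-4\fe_i$. For $i=0$ we take the pair from Section \ref{s6}.

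Suppose that the $i$-th pair is given, and write $\tau=\tau^{(i)}$. Proposition \ref{picard} produces a corrected pair $(w,c)$ and a function $b$, with $|b|\le1$ on $\cD(a_i-\fe_i)$. By Lemma \ref{small}, $|b|\le\exp(-\tau^{-c})$ on $I(\sR/2)$, with $c$ independent of $i$.

The two constants and three circles theorems extend this bound to a polydisc of radius comparable to $R/L$, dividing the exponent $\tau^{-c}$ by at most $C\log(1/\tau)$. Every point of $\cD(a_i-2\fe_i)$ is reached from there by a chain of $O(i+1)$ balls, and each ball divides the exponent by a constant. Since $\tau=(\tau^{(0)})^{2^i}$, we conclude that
\[
|b|\le\exp(-\tau^{-c/2})\qquad\text{on }\cD(a_i-2\fe_i).
\]
By \eqref{controlled}, $\cF(w,c)$ is then negligible on $\{|x|\le\ell_\tau\}$. Proposition \ref{exact}(ii) provides $\hat w$ on $\cD(a_i-3\fe_i)$, and we take
\[
\big(w+(1-\chi_{\tau^2})\hat w,\ c\big)
\]
as the next pair, on $\cD(a_i-4\fe_i)$.

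This pair represents $u$ for $t\le-\tau^2$, and $c$ is constant in time for $t\ge-2\tau^2$. Since $2\ell_{\tau^2}\le\ell_\tau/100$, its residual is negligible on the support of the new cutoff $\Xi$, and so it is less than $(\tau^2)^{1/10}$. The first norms in (A2) and (A3) increase by at most $\tau^{1/30}$ at each step, so they stay below $\delta_1/2$. The last bound in (A2) is preserved if we fix $C_0:=C_1+1$. This completes the induction.

We have $a_i\ge R/2$ for all $i$, and the functions $c(\cdot,0)$ converge uniformly on $\cD(R/2)$ to a holomorphic function $c_\infty$. Let $\mathcal M:=\{(c_\infty(z),z):z\in\R^m,\ |z|<R/2\}$, and work in $\{|x|<R,\ |z|<R/2\}$.

For $-\tau^{(0)}<t<0$, Step 1 of Proposition \ref{exact} shows that all free boundary points are regular. Each slice of the ice is nonempty, and it shrinks to $c_\infty(z)$ as $t\uparrow0$. So the ice at time zero is exactly $\mathcal M$, and all its points are singular.

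For $t>0$ the ice is contained in $\mathcal M$, which has measure zero. Hence $\Heat u=1$ there and $\theta$ is caloric. By the strong maximum principle $\theta>0$, and therefore $u>0$. This proves (a).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
In case (a), all nearby singular points belong to $\Sigma_m$, by (F3) and Lemma \ref{secant}.

In case (b), choose $e\in\ker A_{Z_0}$ with $P(e)\ne0$. The kernel of the orthogonal projection onto $\ker A_{Z_0}\cap e^\perp$ does not meet the compact set $\Tan(\Sigma,Z_0)$. So there are a rational linear map $\pi\colon\R^{n+1}\to\R^{m-1}$ and an integer $j$ such that
\[
|Z-Z_0|\le j\,|\pi(Z-Z_0)|\qquad\text{for all }Z\in\Sigma\text{ with }|Z-Z_0|<1/j .
\]
The points $Z_0$ with given $\pi$ and $j$ lie on countably many Lipschitz images of subsets of $\R^{m-1}$. For $m=1$, the inequality says that $Z_0$ is isolated. This proves Corollary \ref{cor1}.

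The points of $\Sigma_0$ are isolated by Lemma \ref{secant}. So, for $n=3$, every point of $\Sigma\setminus\Sigma_2$ has a neighborhood in which $\Sigma$ is a point or an analytic curve in a single time slice. Corollary \ref{cor2} follows, since $\Sigma$ is closed.
\end{proof}

\end{document}
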